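\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\CM}{\mathcal{M}}
\newcommand{\MB}{\overline{\mathcal{M}}}
\newcommand{\QQ}{\mathbb{Q}}

\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\Gor}{Gor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cont}{cont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The growth of the tautological rings of moduli spaces of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the tautological ring of $\MB_g$ has dimension $g^{g+o(g)}$, and that its intersection pairing in codimension $d$ has rank $g^{\min(d,\,g,\,3g-d)+o(g)}$. We also prove an $S_n$--equivariant version for $\MB_{g,n}$.
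\end{abstract}

\maketitle

\section{Introduction}

Let $\MB_{g,n}$ be the moduli space of stable genus $g$ curves with $n$ marked points, and let $D=3g-3+n$ be its dimension. We write $R^*(\MB_{g,n})$ for the tautological subring of the rational Chow ring and $\RH^*(\MB_{g,n})$ for its image in cohomology. The Gorenstein quotient $\Gor^*(\MB_{g,n})$ is obtained by dividing out the classes which pair to zero with every tautological class. Thus there are $S_n$-equivariant surjections
$$
R^d(\MB_{g,n})\to \RH^{2d}(\MB_{g,n})\to \Gor^d(\MB_{g,n}),
$$
and $\dim\Gor^d$ is the rank of the intersection pairing between $R^d$ and $R^{D-d}$. For a representation $W$ of $S_n$, let $m_\lambda(W)$ be the multiplicity in $W$ of the irreducible representation $V_\lambda$. We find the order of growth of these multiplicities in large genus.

\begin{theorem}
\label{main}
Let $g$ be sufficiently large and $0\le n\le g$. Let $\lambda$ be a Young diagram with $n$ boxes and at most $g/(\log g)^2$ rows, and let $0\le d\le D$. If $n>0$, assume that $\min(d,D-d)\ge g/\log g$. Then
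\begin{equation}
\label{eq:main}
m_\lambda\left(\Gor^d(\MB_{g,n})\right)=\dim V_\lambda\cdot g^{\min(d,\,g,\,D-d)}\cdot e^{O(g\log\log g)}.
\end{equation}
If $d\le D-g$, the same formula holds for $R^d(\MB_{g,n})$ and for $\RH^{2d}(\MB_{g,n})$.
\end{theorem}

Here and below the implied constants are absolute. For $n=0$ the exponent increases linearly up to codimension $g$, is constant up to codimension $2g-3$, and then decreases linearly.

The tautological ring is spanned by decorated boundary strata, and the relations between them are not known in general (see \cite{PPZ} and the survey \cite{Larson}). Our upper bound for $R^d$ is a count of these generators. So the theorem says that for $d\le D-g$ all the relations together, known or not, reduce the count by a factor of at most $g^{o(g)}$.

Let $K^*(\MB_g)$ be the kernel of $\RH^*(\MB_g)\to\Gor^*(\MB_g)$. It measures the failure of Poincar\'e duality for tautological classes.

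\begin{corollary}
\label{cor:total}
Each of the spaces $R^*(\MB_g)$, $\RH^*(\MB_g)$, $\Gor^*(\MB_g)$ and $K^*(\MB_g)$ has dimension $g^g e^{O(g\log\log g)}$ as $g\to\infty$. The classes of algebraic cycles span a subspace of dimension at least $g^g e^{-O(g\log\log g)}$ in $\Hh^*(\MB_g)/\RH^*(\MB_g)$.
\end{corollary}

It is instructive to set these numbers beside the Euler characteristics. Harer and Zagier \cite{HZ} showed that $|\chi(\CM_g)|=g^{2g}e^{O(g)}$. In Gorsky's formula \cite{Gorsky} for the $S_n$-equivariant Euler characteristic of $\CM_{g,n}$, the identity automorphism contributes the term $\chi^{orb}(\CM_g)(1+p_1t)^{2-2g}$. For $n\le g$ this term contains $V_\lambda$ with multiplicity $\pm\dim V_\lambda\cdot g^{2g}e^{O(g)}$. Formula \eqref{eq:main} has the same shape, and its largest exponent is half as large. The order $g^g$ also occurs, for even $g$, in the top weight Euler characteristic of $\CM_g$ \cite{CFGP,Borinsky}. In contrast, the tautological ring of the open space $\CM_g$ has dimension $e^{O(\sqrt g)}$ by Looijenga's vanishing theorem \cite{Looijenga}.

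Independence of tautological classes in low codimension was studied in \cite{Edidin} and \cite{AL}, and asymptotics for fixed genus and large $n$ in \cite{CK}. Faber and Pandharipande \cite{FP} bounded the number of rows of the diagrams occurring in $\RH^*(\MB_{g,n})$. The existence of non-tautological algebraic classes is due to Graber and Pandharipande \cite{GP}, and that of non-zero classes in the kernel of the pairing to Petersen and Tommasi \cite{PT}. Corollary \ref{cor:total} uses the extensions of these two results by van Zelm \cite{vZ} and Canning \cite{Canning}.

We do not solve the harder problem of finding the growth of the individual Betti numbers of $\CM_g$ or $\MB_g$. Also, for $d>D-g$ we determine the growth only for $\Gor^d$. For $R^d$ and $\RH^{2d}$ in that range, \eqref{eq:main} is only a lower bound.

The proof has two steps. In Section \ref{sec:test} we pair boundary strata with families of curves parametrized by products of genus zero moduli spaces. Proving independence by test families is a classical method, used for example in \cite{Edidin} and \cite{Pand}. The families here are chosen so that the intersection matrix has non-negative entries, no zero columns, and few non-zero entries in each row. This gives a lower bound in one codimension close to $g$ (Theorem \ref{th:layers}). In Section \ref{sec:moduli} we reach all other codimensions by attaching about $\log g$ tails of equal genus to a central component, and we prove the matching upper bound.

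\section{Intersection numbers of boundary strata}
\label{sec:test}

For a stable graph $\Gamma$, let $\MB_\Gamma$ be the product of the moduli spaces attached to its vertices, let $\xi_\Gamma:\MB_\Gamma\to\MB_{g,n}$ be the gluing map, and put $[\Gamma]=\xi_{\Gamma*}(1)$.

A \emph{generic $(\Theta,\Gamma)$-graph} is a stable graph $G$ with contractions $G\to\Theta$ and $G\to\Gamma$ such that no edge is contracted by both. The edges which survive in $\Gamma$ will be called $\Gamma$-edges, and those which survive in both graphs will be called \emph{shared}. The preimage of a vertex of $\Gamma$ is a connected subgraph of $G$ whose genus is the genus of that vertex. We call it a \emph{block}.

\begin{theorem}[{\cite[Appendix A]{GP}}]
\label{th:GP}
The ring $R^*(\MB_{g,n})$ is spanned by the classes $\xi_{\Gamma*}(x)$, where $x$ is a monomial in the $\psi$ and $\kappa$ classes of the factors of $\MB_\Gamma$. The pullback of a tautological class under a gluing map is a sum of products of tautological classes of the factors. Moreover,
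\begin{equation}
\label{eq:excess}
\xi_\Theta^*\,\xi_{\Gamma*}(x)=\sum_G \xi_{G,\Theta*}\Bigl(\xi_{G,\Gamma}^*(x)\prod_{e\ \mathrm{shared}}(-\psi_e-\psi'_e)\Bigr).
\end{equation}
The sum is over the isomorphism classes of generic $(\Theta,\Gamma)$-graphs, $\xi_{G,\Theta}$ and $\xi_{G,\Gamma}$ are the gluing maps from $\MB_G$ to $\MB_\Theta$ and $\MB_\Gamma$, and $\psi_e,\psi_e'$ are the cotangent classes at the two halves of $e$.
\end{theorem}

\begin{definition}
A \emph{test graph} is a stable graph $\Theta$ with three kinds of vertices: \emph{anchors} of genus at least $3$, \emph{connectors} of genus $0$, and \emph{caps} of genus $1$ and valence $1$. Every connector is joined by single edges to two caps and to at least two distinct anchors. There are no other edges, and all legs are attached to anchors.

The \emph{test class} $T_\Theta$ is the image under $\xi_{\Theta*}$ of the product of the fundamental classes at the connectors and of tautological zero-cycles of degree $1$ at all other vertices.
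\end{definition}

The class $T_\Theta$ is tautological. Geometrically, the anchors and caps are fixed pointed curves, and the connectors vary freely. We compute $T_\Theta\cdot[\Gamma]$ by \eqref{eq:excess}. A term which has positive degree on the factor of an anchor or a cap is killed by the zero-cycle on that factor. So it is enough to consider those $G$ in which the anchors and caps are not degenerated. We call such $G$ \emph{admissible}.

In an admissible graph every connector $v$ is replaced by a stable tree of genus zero vertices. Adding the adjacent anchors and the two caps as leaves, we get a tree $\tau_v\subset G$. Every edge of $G$ lies in exactly one of these trees. The internal edges of $\tau_v$ are contracted in $\Theta$, so they are all $\Gamma$-edges. The connected components left after deleting the $\Gamma$-edges from $\tau_v$ will be called \emph{pieces}. Each piece contains at most one internal vertex of $\tau_v$.

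\begin{lemma}
\label{lem:pieces}
Suppose that all vertices of $\Gamma$ have genus at least $3$, and that their number equals the number of anchors of $\Theta$. Let $G$ be admissible. Then every block and every piece contains exactly one anchor. In particular, the anchors are identified with the vertices of $\Gamma$, and the $\Gamma$-edges of $\tau_v$ form a subtree of $\Gamma$ whose vertices are the anchors adjacent to $v$.
\end{lemma}

\begin{proof}
A block without anchors lies in a single tree $\tau_v$. Its genus is then at most $2$, which is impossible. There are as many blocks as anchors, so each block contains exactly one anchor. Every piece lies in a block and hence contains at most one anchor. A piece without anchors would be a whole block. The last assertion follows by contracting each piece of $\tau_v$ to a point.
\end{proof}

The first application accounts for the marked points. Strata with the markings distributed among their components were used in a similar way in \cite{FP}.

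\begin{lemma}
\label{lem:chain}
If $\ell\ge2$ and $r\ge5\ell$, then $\Gor^{\ell-1}(\MB_{r,n})$ contains the representation $(\QQ^\ell)^{\otimes n}$ of $S_n$.
\end{lemma}

\begin{proof}
For a function $u:\{1,\ldots,n\}\to\{1,\ldots,\ell\}$, let $\Gamma_u$ be the chain of $\ell$ vertices of genera
$$
3,\ 5,\ldots,5,\ r-5\ell+7,
$$
with the $j$th leg at the vertex number $u(j)$. Let $\Theta_u$ be the test graph with $\ell$ anchors of genera $3,\ldots,3,\ r-5\ell+5$, with the $j$th leg at the anchor number $u(j)$, and with one connector between the anchors $i$ and $i+1$ for each $i<\ell$. Both graphs have genus $r$, and $T_{\Theta_u}$ has dimension $\ell-1$.

Let $G$ be an admissible $(\Theta_u,\Gamma_{u'})$-graph. By Lemma \ref{lem:pieces}, consecutive anchors correspond to adjacent vertices of $\Gamma_{u'}$. The last anchor has genus greater than $3$ and cannot correspond to the first vertex. Hence the anchor $i$ corresponds to the vertex $i$ for all $i$, and $u=u'$.

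The first block has genus $3$ and contains no caps, so both caps of the first connector lie in the second block. By induction, both caps of the $i$th connector lie in the block $i+1$. The unique $\Gamma_{u'}$-edge in the tree of this connector therefore separates the anchor $i$ from the other three leaves. By stability it is the edge at this anchor, and the tree has no internal edges. So $G=\Theta_u$, and every connector contributes the factor $-\int_{\MB_{0,4}}\psi=-1$. We obtain
$$
T_{\Theta_u}\cdot[\Gamma_{u'}]=(-1)^{\ell-1}\delta_{u,u'}.
$$
Thus the classes $[\Gamma_u]$ are independent in $\Gor^{\ell-1}(\MB_{r,n})$. The group $S_n$ permutes them as it permutes the standard basis of $(\QQ^\ell)^{\otimes n}$.
\end{proof}

The second application is the source of the factorial growth.

\begin{theorem}
\label{th:layers}
Let $a,b,m$ be positive integers, let $k=ab$, and let $h\ge k(m+3)+2am+7$. Then
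\begin{equation}
\label{eq:layers}
\dim\Gor^{k(m+1)}(\MB_h)\ \ge\ \frac{(k!)^{m-1}}{(b!)^{2am}\,(am+2)!\ m^{am}}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\gamma=h-k(m+3)-2am-3\ge4$. Consider $am+2$ vertices: two \emph{terminals} $s,t$, and the \emph{middle vertices} $(i,\alpha)$ with $1\le i\le m$ and $1\le\alpha\le a$. Let $F$ be the set of tuples $f=(f_1,\ldots,f_m)$ of maps $f_i:\{1,\ldots,k\}\to\{1,\ldots,a\}$ all of whose fibers have $b$ elements. A tuple $f$ determines $k$ sequences
\begin{equation}
\label{eq:path}
s,\ (1,f_1(j)),\ (2,f_2(j)),\ \ldots,\ (m,f_m(j)),\ t\qquad(1\le j\le k).
\end{equation}

Let $\Gamma_f$ be the edge-disjoint union of the $k$ paths \eqref{eq:path}. We give genus $3$ to its middle vertices, and genera $4+k$ and $\gamma+k$ to $s$ and $t$. Note that \emph{the distance between the terminals in $\Gamma_f$ equals $m+1$.}

Let $\Theta_f$ be the test graph whose anchors are the same $am+2$ vertices, and whose $j$th connector is joined to the $m+2$ anchors \eqref{eq:path}. Here the middle anchors have genus $3$, while $s$ and $t$ have genera $4$ and $\gamma$.

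In both graphs the first Betti number is $k(m+1)-am-1$ and the genera of the vertices add up to $3am+4+\gamma+2k$. So both have genus $h$. The connectors have valence $m+4$, hence the dimension of $T_{\Theta_f}$ and the codimension of $[\Gamma_f]$ are both equal to $k(m+1)$.

We now compute $T_{\Theta_f}\cdot[\Gamma]$ for $\Gamma=\Gamma_{f'}$. Let $G$ be admissible, and apply Lemma \ref{lem:pieces}. The anchors $s$ and $t$ have genus at least $4$, so they correspond to the two terminals of $\Gamma$. All other blocks have genus $3$ and contain no caps. For each connector $v$, the $\Gamma$-edges of $\tau_v$ form a subtree of $\Gamma$ with $m+1$ edges which contains both terminals. The terminals are at distance $m+1$, so this subtree is a shortest path between them.

It follows that the piece of each middle anchor in $\tau_v$ meets exactly two $\Gamma$-edges of $\tau_v$. It therefore consists of this anchor and one trivalent internal vertex. The two caps of $v$ lie in the pieces of $s$ and $t$, and there are two cases.

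Suppose that for some $v$ both caps lie in the same piece. By stability, the piece of the other terminal consists of this terminal alone. Its edge in $\tau_v$ is shared, and it joins an anchor to a trivalent vertex of genus zero. One cotangent class of this edge is killed by the zero-cycle at the anchor, and the other vanishes on $\MB_{0,3}$. So $G$ contributes $0$.

Otherwise, for every $v$ each of the two terminal pieces contains one cap. Then the internal vertices of $\tau_v$ form a chain of $m+2$ trivalent vertices, and no edge is shared. So $G$ contributes $1$.

Thus $T_{\Theta_f}\cdot[\Gamma]$ is the number of graphs $G$ of the second kind. This has two consequences.
\begin{enumerate}
\item[(i)] $T_{\Theta_f}\cdot[\Gamma_f]>0$. Indeed, each connector can be degenerated to the chain which visits its anchors in the order \eqref{eq:path} and has one cap at each end.
\item[(ii)] For fixed $f$, at most $m^{am}$ isomorphism classes of graphs $\Gamma=\Gamma_{f'}$ satisfy $T_{\Theta_f}\cdot[\Gamma]\ne0$. Indeed, choose $G$ of the second kind, and record for each middle anchor its distance in $\Gamma$ from the anchor $s$. This number lies in $\{1,\ldots,m\}$. The recorded numbers determine the order in which each connector visits its anchors. The blocks of $s$ and $t$ are the vertices of genera $4+k$ and $\gamma+k$, since each contains $k$ caps. So $\Gamma$ is determined.
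\end{enumerate}

Form the matrix of the numbers $T_{\Theta_f}\cdot[\Gamma]$, with rows indexed by $f\in F$ and columns indexed by the isomorphism classes of the graphs $\Gamma_{f'}$. Choose a set of rows which is a basis of the row space. By (i), every column has a non-zero entry in one of the chosen rows. By (ii), the rank is therefore at least the number of columns divided by $m^{am}$.

It remains to count the columns. We have $|F|=\left(k!/(b!)^a\right)^m$. To recover $f$ from the abstract graph $\Gamma_f$, it suffices to label the vertices, to number the $k$ edges at $s$, and to match the $b$ incoming edges with the $b$ outgoing edges at each middle vertex. So an isomorphism class arises from at most $(am+2)!\,k!\,(b!)^{am}$ tuples $f$. This gives \eqref{eq:layers}.
\end{proof}

\begin{example}
Let $a=b=m=1$ and $h=13$. Then $\Gamma_f$ is a chain with genera $5,3,5$. The test family is parametrized by $\MB_{0,5}$: curves of genus $4$ are attached at the points $s,t$, a curve of genus $3$ at a third point, and elliptic curves at the points $p,q$. A node cutting off a curve of genus $5$ occurs along the boundary divisors $D_{sp},D_{sq},D_{tp},D_{tq},D_{st}$. Two of these divisors meet only at the points $D_{sp}\cap D_{tq}$ and $D_{sq}\cap D_{tp}$. Since $|\Aut\Gamma_f|=2$, we get $T_{\Theta_f}\cdot[\Gamma_f]=4$, which is the number of graphs $G$ of the second kind.
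\end{example}

\begin{corollary}
\label{cor:one}
For every sufficiently large $h$ there is an integer $d_1$ with $1\le d_1\le h$ such that
$$
\log\dim\Gor^{d_1}(\MB_h)\ge h\log h-O(h\log\log h).
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{th:layers} with
$$
m=b=\lfloor\log h\rfloor,\qquad a=\left\lfloor\frac{h-7}{m(m+5)}\right\rfloor,\qquad d_1=k(m+1).
$$
Then $k=am$ and $km=h+O(h/\log h)$. Hence
$$
(m-1)\log k!=h\log h+O(h\log\log h).
$$
The logarithms of the three factors in the denominator of \eqref{eq:layers} are $O(h\log\log h)$, $O(h)$ and $O(h)$ respectively.
\end{proof}

\section{Tautological rings in large genus}
\label{sec:moduli}

We will use Schur--Weyl duality and the hook-content formula in the form
\begin{equation}
\label{eq:content}
m_\lambda\left((\QQ^\ell)^{\otimes n}\right)=\frac{\dim V_\lambda}{n!}\prod_{x\in\lambda}(\ell+\cont(x)),
\end{equation}
where the content of a box is its column number minus its row number.

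\begin{proposition}
\label{prop:upper}
For $n\le g$ and for all $d$ and $\lambda$,
$$
m_\lambda\left(R^d(\MB_{g,n})\right)\le\dim V_\lambda\cdot g^{\min(d,g)}e^{O(g)}.
$$
\end{proposition}

\begin{proof}
We count the generators from Theorem \ref{th:GP}. The underlying graph has at most $3g$ vertices and at most $4g$ edges, and its first Betti number $\beta$ is at most $\min(d,g)$. Forget the legs for a moment. There are $e^{O(g)}$ choices for an unlabeled spanning tree. The other edges form a multiset of $\beta$ pairs of vertices, and the number of these is at most
$$
\frac{(9g^2+\beta)^\beta}{\beta!}\le(10g)^\beta\,\frac{g^\beta}{\beta!}\le g^\beta(10e)^g.
$$

Next we choose the genera of the vertices, the $\kappa$ monomials, and the exponents of $\psi$ at the half-edges. We also choose the set $S$ of pairs (vertex, exponent of $\psi$) which occur at the legs. All these data can be encoded by a sequence of $O(g)$ non-negative integers with sum $O(g)$. So there are $e^{O(g)}$ choices.

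Once they are made, a generator is determined by a map $\{1,\ldots,n\}\to S$, and $|S|\le n$. The span of these generators is therefore a subquotient of $(\QQ^n)^{\otimes n}$. By \eqref{eq:content}, it contains $V_\lambda$ at most $\dim V_\lambda\cdot(2n)^n/n!\le(2e)^g\dim V_\lambda$ times.
\end{proof}

For the lower bound, suppose that
$$
g=Nh+r,\qquad N\ge2,\qquad 2\le r<h.
$$
Let $\Sigma$ be the stable graph with a central vertex of genus $r$, which carries all the legs, and with $N$ vertices of genus $h$, each joined to the center by one edge. We have the gluing and the forgetful maps
$$
\MB_{g,n}\xleftarrow{\ \xi\ }\MB_\Sigma=\MB_{r,n+N}\times(\MB_{h,1})^N\xrightarrow{\ \pi\ }\MB_{r,n}\times(\MB_h)^N.
$$
Let $\psi_i$ and $\psi_i'$ be the cotangent classes of the $i$th edge on the side of the tail and of the center respectively. Define an $S_n$-equivariant map
$$
\Phi:\Hh^{even}(\MB_{r,n})\otimes\Hh^{even}(\MB_h)^{\otimes N}\to\Hh^{even}(\MB_{g,n}),\qquad
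\Phi(x)=\xi_*(\psi_1\cdots\psi_N\cdot\pi^*x).
$$
It raises the codimension by $2N$. It takes products of tautological classes to tautological classes, and products of algebraic classes to algebraic classes.

\begin{lemma}
\label{lem:tails}
There is a constant $c\ne0$ such that
$$
\pi_*\xi^*\Phi(x)=c\sum_{\sigma\in S_N}\sigma(x),
$$
where $S_N$ permutes the factors $\MB_h$.
\end{lemma}

\begin{proof}
Call an edge of a stable graph \emph{special} if it is separating and one of its sides has genus $h$ and no legs. We claim that for any contraction $G\to\Sigma$ the special edges of $G$ are exactly the $N$ edges of $\Sigma$.

Consider a separating edge inside one of the tails. One of its sides lies in this tail. By stability the rest of the tail has positive genus, so this side has genus less than $h$. The other side has genus greater than $g-h\ge h$. So the edge is not special.

Now consider a separating edge inside the center. A side containing $j$ tails has genus $jh+r'$, where $0\le r'\le r<h$. If it has genus $h$ and no legs, then $j=1$ and $r'=0$. Its central part is then a subgraph of genus zero with two outgoing half-edges, which contradicts stability. This proves the claim.

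Hence the generic $(\Sigma,\Sigma)$-graphs are given by $\Sigma$ itself and the elements of $\Aut\Sigma=S_N$. By \eqref{eq:excess} and the projection formula, the lemma holds with
$$
c=\pi_*\prod_{i=1}^N\psi_i(-\psi_i-\psi_i').
$$
The fibers of $\pi$ have dimension $2N$, so $c$ is a number, and $\psi_i^2$ vanishes on a fiber. By the dilaton equation,
\[
c=(-1)^N(2h-2)^N\prod_{j=0}^{N-1}(2r-2+n+j)\ne0.\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:sym}
The representation $\Gor^{j+2N}(\MB_{g,n})$ of $S_n$ contains the degree $j$ part of
$$
\Gor^*(\MB_{r,n})\otimes\Sym^N\Gor^*(\MB_h).
$$
\end{proposition}

\begin{proof}
Let $x\in\RH^*(\MB_{r,n})\otimes\RH^*(\MB_h)^{\otimes N}$ have codimension $j$, and suppose that $\Phi(x)$ vanishes in $\Gor^*(\MB_{g,n})$. If $y$ is a product of tautological classes, then $\xi_*\pi^*y$ is tautological. By Lemma \ref{lem:tails},
$$
0=\int\Phi(x)\cdot\xi_*\pi^*y=c\int\sum_\sigma\sigma(x)\cdot y.
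$$
A tensor product of perfect pairings is perfect, so $x$ maps to zero in $\Gor^*(\MB_{r,n})\otimes\Sym^N\Gor^*(\MB_h)$. The degree $j$ part of the latter space is therefore a subquotient of $\Gor^{j+2N}(\MB_{g,n})$, and hence a direct summand.
\end{proof}

From now on $g$ is large, and we fix the parameters as follows:
\begin{equation}
\label{eq:param}
N=\lfloor\log g\rfloor,\qquad h=\left\lfloor\frac{2g}{2N+1}\right\rfloor,\qquad r=g-Nh,\qquad \ell=2\left\lceil\frac{g}{(\log g)^2}\right\rceil.
\end{equation}
Then $h/2\le r<h/2+N+1$, so that $5\ell\le r<h$. Let $d_1$ be as in Corollary \ref{cor:one}, and put $d_2=3h-3-d_1\ge2h-3$. The spaces $\Gor^{d_1}(\MB_h)$ and $\Gor^{d_2}(\MB_h)$ are dual. Their common dimension $\rho$ satisfies
\begin{equation}
\label{eq:rho}
\log\rho\ge h\log g-O(h\log\log g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The representations $\Gor^d$ and $\Gor^{D-d}$ of $S_n$ are dual, hence isomorphic. So Proposition \ref{prop:upper} gives all the upper bounds. Since $R^d$ and $\RH^{2d}$ surject onto $\Gor^d$, it remains to prove the lower bound in \eqref{eq:main} for $d\le D/2$. In this range $d\le2g$, and the exponent in \eqref{eq:main} equals $\min(d,g)$.

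If $n=0$ and $d<g/\log g$, then $g^d\le e^g$, and we only need $\Gor^d\ne0$. This holds because $\kappa_1$ is ample. Assume therefore that $d\ge g/\log g$, and put
$$
d'=d-2N-(\ell-1)\ge0.
$$
By Lemma \ref{lem:chain} and Proposition \ref{prop:sym},
\begin{equation}
\label{eq:product}
m_\lambda\left(\Gor^d(\MB_{g,n})\right)\ge m_\lambda\left((\QQ^\ell)^{\otimes n}\right)\cdot\dim\left(\Sym^N\Gor^*(\MB_h)\right)_{d'}.
\end{equation}
The diagram $\lambda$ has at most $\ell/2$ rows. By \eqref{eq:content}, the first factor is at least
\begin{equation}
\label{eq:first}
\dim V_\lambda\cdot\frac{(\ell/2)^n}{n!}\ge\dim V_\lambda\cdot\left(\frac{\ell}{2g}\right)^n\ge\dim V_\lambda\cdot(\log g)^{-2g}.
\end{equation}

To estimate the second factor, consider the sequence of pairs
$$
(p,q)=(0,0),\ (1,0),\ \ldots,\ (N-1,0),\ (N-2,1),\ \ldots,\ (0,N-1).
$$
Along this sequence the number $pd_1+qd_2$ increases in steps of at most $3h-3$. Since $\ell\ge3N+2$, its last value satisfies
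$$
(N-1)d_2+3h-3\ge(2N+1)h-3N>2g-5N-1\ge d'.
$$
Take the last pair with $pd_1+qd_2\le d'$. Then $d'=pd_1+qd_2+j$ with $0\le j\le3h-3$. Either $p+q=N-1$, or $q=0$ and $(p+1)h\ge(p+1)d_1>d'$. In both cases
\begin{equation}
\label{eq:pq}
\min(d,g)-O(g/\log g)\le(p+q)h\le g.
\end{equation}

Fix a homogeneous basis of $\Gor^*(\MB_h)$ containing $1$. It has an element of degree $j$, again because $\kappa_1$ is ample. Consider the monomials in $\Sym^N$ made of this element, $p$ basis elements of degree $d_1$, $q$ basis elements of degree $d_2$, and $N-1-p-q$ copies of $1$. They have degree $d'$, and there are at least $\rho^{p+q}/N!$ of them. By \eqref{eq:rho} and \eqref{eq:pq},
$$
\log\dim\left(\Sym^N\Gor^*(\MB_h)\right)_{d'}\ge\min(d,g)\log g-O(g\log\log g).
$$
Together with \eqref{eq:product} and \eqref{eq:first}, this is the required bound.
\end{proof}

The last two assertions of Corollary \ref{cor:total} need one class of each kind to start from.

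\begin{theorem}[\cite{Canning}, \cite{vZ}]
\label{th:seed}
For every $r\ge12$ the space $K^*(\MB_r)$ is non-zero, and the class of the closure of the bielliptic locus in $\Hh^*(\MB_r)$ is not tautological.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:total}]
All four upper bounds follow from Proposition \ref{prop:upper}. The lower bounds for $R^*$, $\RH^*$ and $\Gor^*$ follow from Theorem \ref{main} with $n=0$ and $d=g$.

Keep the parameters \eqref{eq:param}, and let $W$ be the space of symmetric tensors in $\RH^*(\MB_h)^{\otimes N}$. Since $Nh=g-O(g/\log g)$, inequality \eqref{eq:rho} gives
$$
\dim W\ge\rho^N/N!\ge g^ge^{-O(g\log\log g)}.
$$
For $w\in W$ and a non-zero class $z\in\Hh^{even}(\MB_r)$, Lemma \ref{lem:tails} gives
\begin{equation}
\label{eq:inj}
\pi_*\xi^*\Phi(z\otimes w)=c\,N!\ z\otimes w.
\end{equation}
In particular, the map $w\mapsto\Phi(z\otimes w)$ is injective. We apply this to the two classes provided by Theorem \ref{th:seed}.

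First let $z\in K^*(\MB_r)$. For any tautological class $y$ on $\MB_g$ we have
$$
\int\Phi(z\otimes w)\cdot y=\int(z\otimes w)\cdot\pi_*(\psi_1\cdots\psi_N\cdot\xi^*y)=0,
$$
because the pushforward is a sum of products of tautological classes by Theorem \ref{th:GP}. Hence $\Phi(z\otimes W)\subset K^*(\MB_g)$.

Now let $z$ be algebraic and not tautological. The classes $\Phi(z\otimes w)$ are algebraic. If one of them with $w\ne0$ were tautological, then by \eqref{eq:inj} and Theorem \ref{th:GP} the class $z\otimes w$ would lie in $\RH^*(\MB_r)\otimes\RH^*(\MB_h)^{\otimes N}$, and $z$ would be tautological. So $W$ embeds into $\Hh^*(\MB_g)/\RH^*(\MB_g)$, with image spanned by algebraic classes.
\end{proof}

\end{document}
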